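# Proof of a fluctuation-induced first order stripe transition in a frustrated magnetic film

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cannas, Stariolo and Tamarit argued, from simulations and a Hartree approximation, that stripes in thin magnetic films melt through a weak first order transition caused by fluctuations. We prove that such a transition occurs, in infinite volume and at fixed coupling, when the antiferromagnetic interaction is cut off beyond second neighbours. The proof covers an Ising film with a large but finite number of layers and the corresponding Landau–Ginzburg model. Mean field theory predicts a continuous transition for both. We obtain the transition temperature and the latent heat in closed form to leading order, and we prove that the energy histogram has two peaks. The monolayer with the full dipolar tail remains open.

---

Thin magnetic films with a perpendicular easy axis form stripes, because exchange aligns neighbouring moments while the dipolar interaction opposes a net magnetization. On heating, the stripes give way to a state of fourfold symmetry, the tetragonal liquid. This state was predicted by Abanov et al. [1], found in simulations by Booth et al. [2], and imaged in Fe on Cu(100) [3].

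Cannas, Stariolo and Tamarit [4] observed double-peaked energy histograms for the dipolar Ising model on lattices of side up to 64. They attributed them to Brazovskii's mechanism [5], which they supported by a Hartree calculation. Later simulations found an intermediate nematic phase at some couplings [6], and disagree about the order of the transition to stripes of unit width [6,7]. Cutting off the interaction at second neighbours gives the $J_1$–$J_2$ model, where the same question is debated. Several studies find a first order window just above $J_2/J_1=1/2$ [8]. Others find it much narrower or much wider, or cannot reach the asymptotic regime [9].

The known rigorous methods for first order transitions in planar spin models use a large entropy gap, a narrow interaction well, or a mean field theory that is already discontinuous [10]. We know of no proof, at nonzero coupling, of a transition made discontinuous by Brazovskii's mechanism. In this letter we give one. The discontinuity is established for the exact free energy, without any approximation.

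We place a column of $P$ Ising spins, with $P$ even, on each site $x=(x_1,x_2)$ of an $L\times L$ torus $\Lambda$. The column sums $S_x$ interact through first and second neighbours:

$$
\mathcal H=\frac1P\Big[-(2-\varepsilon)\sum_{\rm nn}S_xS_y+\sum_{\rm nnn}S_xS_y\Big]=\frac1{2P}\langle S,(\omega-4)S\rangle, \tag{1}
$$

$$
\omega(k)=4\varepsilon\cos^2\tfrac{k_1}2\cos^2\tfrac{k_2}2+(16-4\varepsilon)\sin^2\tfrac{k_1}2\sin^2\tfrac{k_2}2 . \tag{2}
$$

For $P=1$ and $2-\varepsilon=2^{3/2}(\delta-1)$, formula (1) would be the Hamiltonian of Ref. [4] with this cutoff, up to the unit of energy. We also treat the Landau–Ginzburg (LG) model, with weight

$$
\exp\Big[-\tfrac12\langle\phi,(\omega+r_0)\phi\rangle-\tfrac u4\sum_x\phi_x^4\Big]. \tag{3}
$$

For small $\varepsilon>0$ the spectrum vanishes only at the stripe wave vectors $(\pi,0)$ and $(0,\pi)$, but it is almost zero along both axes. These lines replace Brazovskii's ring of soft modes. Mean field theory gives a continuous transition, at $T=4$ for (1) and at $r_0=0$ for (3).

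For the film put $u=16/(3P)$. In both models define $\xi,N,\beta,\ell,\lambda$ by

$$
u\,\xi^3\ln\xi=2\pi,\quad N=\frac{\ln\xi}{2\pi},\quad \beta=\frac N\xi,\quad \ell=\lfloor\xi\rfloor,\quad \varepsilon=\frac\lambda{\xi^2}.
$$

The reduced temperature $t$ and the scaled field $\psi$ are given by

$$
\text{LG: } r_0=t\xi^{-2},\ \ \phi=\sqrt{N\xi}\,\psi;\qquad
\text{film: } \frac4T=1-\frac t{4\xi^2},\ \ S=2\sqrt{PN\xi}\,\psi .
$$

A bar denotes a spatial average, and $L$ is always a multiple of $4\ell$. We study $X=(e,M_1,M_2)$, where $M_i=\overline{(-1)^{x_i}\psi}$ are the stripe order parameters. Here $e=\overline{\psi^2}$ for the LG model and $e=\overline{\psi(1-\omega/4)\psi}$ for the film, whose energy per spin is $-3e/(2\xi^2)$.

Let $f(t)=-\lim_L(\beta|\Lambda|)^{-1}\ln Z$, up to a constant fixed below. This limit exists [11] and is concave. The variable conjugate to $t$ is $e/2$.

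The coexistence curve is described by a parameter $q\ge1$:

$$
s=\sqrt{\frac{2+q^2}3},\qquad w^{-3}=\frac{q(3s+q-2)}6,\qquad \lambda=\frac{w^2}4\,[\,q-(q-1)s\,]. \tag{4}
$$

The last expression equals $\lambda_t=3^{2/3}/4$ at $q=1$ and is negative at $q=3$. Hence each $\lambda\in(0,\lambda_t)$ arises from some $q>1$. For this $q$ put

$$
n_d=\frac1w,\quad n_s=\frac1{qw},\quad m_s^2=\frac{(q-1)(s+q)w^2}2,\quad t_c=(q-1)(s-1)w^2-\frac3w . \tag{5}
$$

Set $\rho_d=n_d$ and $\rho_s=n_s+m_s^2$, so that $\rho_s-\rho_d=(q^2-1)w^2/3>0$. The disordered phase and the four stripe phases correspond to the points

$$
X_0=(\rho_d,0,0),\qquad X_{1,2}=(\rho_s,\pm m_s,0),\qquad X_{3,4}=(\rho_s,0,\pm m_s).
$$

**Theorem 1.** *Fix $0<\lambda<\lambda_t$ and a small $\eta>0$. There are $\kappa\in(0,\eta)$ and $\xi_0$ such that both models have the following properties for every $\xi\ge\xi_0$.*

*(a) The free energy is not differentiable at a point $t^*$ with $|t^*-t_c|<\kappa$. The one-sided derivatives satisfy $|2f'(t^*-)-\rho_s|\le\eta$ and $|2f'(t^*+)-\rho_d|\le\eta$.*

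*(b) Let $|t-t_c|\le\kappa$ and let $L$ be large. With probability at least $1-\eta$, $X$ lies within $\eta$ of one of the five points. For fixed $t<t^*$ this holds with the four stripe points alone, and for fixed $t>t^*$ with $X_0$ alone.*

*(c) For each large $L$ there is a $t$ in this window at which the neighbourhood of $X_0$ has probability $1/2$. The histogram of $e$ then has two separated peaks.*

Thus every sufficiently thick film, with $\varepsilon=\lambda\xi^{-2}$, has a first order transition with

$$
T_c=4+\frac{t_c+o(1)}{\xi^2},\qquad \text{latent heat per spin}=\frac{(q^2-1)w^2+o(1)}{2\xi^2}. \tag{6}
$$

The transition is weak, since $\xi^{-2}$ is of order $(\ln P/P)^{2/3}$.

These constants come from the Hartree function

$$
G_t(n,m)=\Phi(n)+\frac t2(n+m^2)+\frac{m^4+6m^2n+3n^2}4,\qquad
\Phi(n)=\sup_{v>0}\Big[\sqrt{v+4\lambda}-\frac{vn}2\Big].
$$

**Theorem 2.** *For all $\lambda>0$ and all $t$, $f(t)\to\min G_t$ as $\xi\to\infty$. For $\lambda\ge\lambda_t$ the limit is differentiable, so all jumps of $f'$ on a bounded interval tend to zero.*

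We first prove Theorem 2. A kink in a limit does not imply a kink at finite $\xi$, so Theorem 1 needs a further contour argument. Throughout, $t$ is bounded, and $o(1)$ tends to zero when first $L\to\infty$ and then $\xi\to\infty$, uniformly over the states considered.

**Lemma 1.** *Minimizers of $G_t$ have $n\le n_0:=(4\lambda)^{-1/2}$. If $\lambda\ge\lambda_t$, the minimizing pair $(n,m^2)$ is unique. If $\lambda<\lambda_t$ and $t=t_c$, the minimizers are exactly $(n_d,0)$ and $(n_s,\pm m_s)$.*

*Proof.* Put $n_*=-t/3$ and $v(n)=(n^{-2}-4\lambda)_+$. Minimizing over $m$ gives $m^2=3(n_*-n)_+$ and leaves a function $\hat G(n)$ with

$$
\hat G'(n)=-\tfrac12v(n)+3(n_*-n)_++\tfrac32(n-n_*)_+ .
$$

For $n>n_0$ this is positive except at $n_*$, which proves the first claim.

Let $n_1=\min(n_0,3^{-1/3})$. Then $\hat G'$ strictly increases, except on $(n_1,n_*)$, where it decreases. If $\lambda\ge\lambda_t$ then $n_1=n_0$, so $\hat G'$ changes sign only once.

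For $\lambda<\lambda_t$, Eqs. (4) and (5) give

$$
v_d:=v(n_d)=(q-1)(s-1)w^2>0,\qquad v_s:=v(n_s)=2m_s^2 .
$$

They also give $n_d-n_*=v_d/3$ and $n_*-n_s=v_s/6$, so both points are critical. With $v_0=qw^2-4\lambda=(q-1)sw^2$,

$$
24[\hat G(n_d)-\hat G(n_s)]=2v_d^2+v_s^2-2v_0(2v_d+v_s)=2(v_d-v_0)^2+(v_s-v_0)^2-3v_0^2=0 .
$$

If $n_s\ge n_1$, then $\hat G'<0$ on $(n_s,n_d)$, contradicting this equality. So $n_s$ and $n_d$ are the minima of the two convex pieces. ∎

We next compute the Gaussian fluctuations. Put $A=\xi^2\omega$ and $y=4\sin^2(k_2/2)$. Integration over $k_1$ gives

$$
\frac1\beta\int\!\frac{d^2k}{(2\pi)^2}\frac1{A+v}
=\frac1\beta\int\!\frac{dk_2/2\pi}{\sqrt{[v+\lambda(4-y)][v+(4\xi^2-\lambda)y]}}
=\frac1{\sqrt{v+4\lambda}}+O(1/N), \tag{7}
$$

locally uniformly in $v>0$. Indeed, for $\xi^{-1}\ll|k_2|\ll1$ the inverse square root is asymptotic to $(2\xi|k_2|)^{-1}(v+4\lambda)^{-1/2}$. This contribution comes from a Lorentzian in $k_1$ whose width is of order $1/(\xi|k_2|)$. The variance is therefore spread uniformly in $\ln|k_2|$ along the hyperbola $|k_1k_2|\sim1/\xi$.

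Let $\gamma$ be the centred Gaussian measure with covariance $[\beta(A+1)]^{-1}$, and let $H$ denote relative entropy. For a state $\nu$ define

$$
F(\nu)=\frac{H(\nu|\gamma)}{\beta|\Lambda|}+\mathbb E_\nu\,\overline{\tfrac{t-1}2\psi^2+\tfrac14\psi^4}+\sqrt{1+4\lambda}.
$$

An upper bound on $F$ bounds both $H/(\beta|\Lambda|)$ and $\mathbb E\,\overline{\psi^4}$. Talagrand's inequality [12] provides a coupling

$$
\psi=Z_1+D,\qquad Z_1\sim\gamma,\qquad \beta\,\mathbb E\langle D,(A+1)D\rangle\le2H(\nu|\gamma). \tag{8}
$$

In particular,

$$
\mathbb E\,\overline{\psi\omega\psi}\le \frac2{N\xi}+\frac{4H(\nu|\gamma)}{\xi^2\beta|\Lambda|}. \tag{9}
$$

The LG measure is proportional to $e^{-\beta\mathcal E}$, where

$$
\mathcal E=\tfrac12\langle\psi,A\psi\rangle+\sum_x\big(\tfrac t2\psi_x^2+\tfrac14\psi_x^4\big).
$$

In the film, $\psi_x$ takes values with spacing $h=O(N^{-1}\xi^{-2})$. We add to each $\psi_x$ an independent variable uniform on $[-h/2,h/2]$, which changes $X$ by $o(1)$ in mean. The film then has a density proportional to $e^{-\beta\tilde{\mathcal E}}$. For the LG model put $\tilde{\mathcal E}=\mathcal E$.

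In either case call the measure $\mu$, and set $\tilde F=F+\mathbb E(\tilde{\mathcal E}-\mathcal E)/|\Lambda|$. Then

$$
\tilde F(\nu)=f_L+\frac{H(\nu|\mu)}{\beta|\Lambda|},\qquad f_L=\min\tilde F .
$$

We fix the constant in $f$ by taking $f=\lim f_L$.

**Lemma 2.** *We have $f_L\le\min G_t+o(1)$. If an event $E$ has $\mu(E)\ge e^{-\kappa\beta|\Lambda|}$ with $\kappa\le1$, then $\nu=\mu(\cdot|E)$ satisfies $F(\nu)\le f_L+\kappa+o(1)$.*

*Proof.* Take a Gaussian trial state with mean $m(-1)^{x_2}$ and covariance $[\beta(A+v)]^{-1}$. By (7), its value of $F$ is $G_t((v+4\lambda)^{-1/2},m)+o(1)$. By Lemma 1 these values approach $\min G_t$. Since $H(\nu|\mu)=-\ln\mu(E)$, both claims follow for the LG model.

For the film we expand the column entropy, as in the Simon–Griffiths construction [13]. Minus the logarithm of the binomial weight, relative to $S=0$, is

$$
W(S)=\sum_{i=1}^{|S|/2}\Big[\ln\Big(1+\frac{2i}P\Big)-\ln\Big(1-\frac{2i-2}P\Big)\Big].
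$$

Put $z=S/P=\sqrt3\,\psi/(2\xi)$. Comparing the sum with integrals gives

$$
-3|z|\le W-P\big(z^2/2+z^4/12\big)\le|z|+Pz^6 .
$$

The smearing changes each quadratic term by at most $C\xi^2h\sum_x(1+|\psi_x|)$, and $\xi^2h=O(1/N)$. Substitution in (1) therefore yields

$$
-\frac CN\sum_x(1+\psi_x^4)\le\tilde{\mathcal E}-\mathcal E+\frac t8\langle\psi,\omega\psi\rangle\le\frac CN\sum_x(1+\psi_x^6). \tag{10}
$$

The left inequality holds everywhere, and the right one holds when $\max|\psi_x|\le\xi$.

In the trial state, reduce each $\psi_x$ modulo $2\xi$ into $[-\xi,\xi)$. The entropy drops by at most the sum of the entropies of the winding numbers. This loss and the changes in the moments are $O(e^{-c\xi^2})$ per site. The upper bound on $f_L$ now follows from (9) and (10).

The same two estimates give $\tilde F\ge F-o(1)(C+F)$ for every state. This proves the second claim. ∎

We now turn to the lower bound, which is the main step. We reveal a small amount of information about the field, chosen so that the remaining fluctuations obey Wick's rule to the extent needed. Write $\|g\|_p=(\mathbb E\,\overline{|g|^p})^{1/p}$, and let $I$ denote mutual information.

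**Lemma 3.** *Fix $C_0$ and $\theta\in(0,1)$. If $F(\nu)\le C_0$, there is a $\sigma$-algebra $\mathcal G$, on an enlarged probability space, with $I(\psi;\mathcal G)\le(C\theta+o(1))\beta|\Lambda|$ and the following property. The fields $m=\mathbb E[\psi|\mathcal G]$, $g=\psi-m$ and $n=\mathbb E[g^2|\mathcal G]$ satisfy*

$$
\mathbb E\,\overline{\psi^4}\ge\mathbb E\,\overline{m^4+6m^2n+3n^2}-o(1). \tag{11}
$$

*Moreover $\|\nabla n\|_2=o(1)$, and averages of $g$ over axis-parallel segments of length $\ell$ are $o(1)$ in mean square. The constant $C$ does not depend on $\theta$.*

*Proof.* We make two noisy observations. The first is $Y=D+\theta^{-1/2}Z_2$, with $D$ from (8) and an independent $Z_2\sim\gamma$. The Gaussian channel bound gives

$$
I(\psi;Y)\le I(D;Y)\le\tfrac12\theta\beta\,\mathbb E\langle D,(A+1)D\rangle\le\theta H(\nu|\gamma).
$$

For the second we use Eldan's decomposition, in the form of Theorem 1 of El Alaoui and Montanari [14], applied conditionally on $Y$. Observe $\psi$ in white noise of variance $\xi/\tau$, where $\tau$ is uniform on $[1,2]$ and is also revealed. That theorem bounds the extra information by $\mathbb E\langle\psi,\psi\rangle/\xi\le C\beta|\Lambda|/N$. It also shows that the conditional covariance $\mathcal K$ obeys

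$$
\mathbb E\operatorname{Tr}\mathcal K^2\le\xi\,\mathbb E\langle\psi,\psi\rangle\le C\xi|\Lambda| . \tag{12}
$$

Let $\mathcal G$ be generated by both observations.

The field $U=\psi-Y=Z_1-\theta^{-1/2}Z_2$ is exactly Gaussian, and $g=U-\mathbb E[U|\mathcal G]$. Hence, for every deterministic linear functional $B$ and every $p$,

$$
(\mathbb E|Bg|^p)^{1/p}\le C_{p,\theta}\,(\operatorname{Var}_\gamma B)^{1/2}. \tag{13}
$$

In the rest of this proof constants may depend on $\theta$.

Fix a large integer $J$, and put $Q_j=\xi^{-j/J}$ and $\Gamma=\xi^{1/J^2}$. For $1\le j\le J$, let $\Omega_j$ be the set of wave vectors for which both $|k_2|$ and $1/(\xi|k_1|)$ lie in $[\Gamma Q_j,\,Q_{j-1}/\Gamma]$. By the computation in (7), each $\Omega_j$ carries a fraction $1/J-2/J^2+o(1)$ of the variance of $\gamma$.

Let $g_j$ be the Fourier projection of $g$ on $\Omega_j$, and put $\tilde g=\sum_jg_j$. By (13),

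$$
\|g\|_p\le C,\qquad \|g_j\|_p\le CJ^{-1/2},\qquad \|g-\tilde g\|_p\le CJ^{-1/2}. \tag{14}
$$

On every $\Omega_j$, both $|k_1|$ and $|k_2|$ lie in $[\Gamma/\xi,1/\Gamma]$. The symbols of a lattice derivative and of a segment average are $O(1/\Gamma)$ there. By (13), these operators applied to $g$ have norm at most $CJ^{-1/2}+o(1)$. Since $J$ is arbitrary, the norm is $o(1)$. The identity $n_x-n_y=\mathbb E[(g_x-g_y)(g_x+g_y)|\mathcal G]$ then gives $\|\nabla n\|_2=o(1)$.

For the fourth moment we use frequency orthogonality, in the manner of Fefferman and Córdoba. Suppose four wave vectors from the sectors sum to zero. The smallest sector index must occur at least twice, since otherwise its $k_2$ cannot be cancelled. The largest must also occur at least twice, because of its $k_1$. So the indices are paired, and

$$
\overline{\tilde g^4}=3\,\overline{\Big(\sum_jg_j^2\Big)^2}-2\sum_j\overline{g_j^4}.
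$$

Put $\tilde n=\sum_j\mathbb E[g_j^2|\mathcal G]$. Jensen's inequality and (14) give

$$
\|g\|_4^4\ge3\|\tilde n\|_2^2-CJ^{-1/2}. \tag{15}
$$

We next claim that, for $r=2$ or $3$ and indices not all equal,

$$
\big\|\mathbb E[g_{j_1}\cdots g_{j_r}|\mathcal G]\big\|_2=o(1). \tag{16}
$$

Let $g'$ be a conditionally independent copy of $g$, and put $O_j=g_jg_j'$. The square of the norm in (16) equals $\mathbb E\,\overline{O_{j_1}\cdots O_{j_r}}$.

Either the smallest or the largest index occurs only once; call it $j$. Put $i=j$ in the first case and $i=j-1$ in the second. By momentum conservation, only the Fourier modes of $O_j$ in the rectangle

$$
|k_1|\le\frac4{\Gamma\xi Q_i},\qquad |k_2|\le\frac{4Q_i}\Gamma
$$

contribute. This rectangle contains at most $C|\Lambda|/(\xi\Gamma^2)$ wave vectors.

Let $\mathcal K_j$ be the compression of $\mathcal K$ to $\Omega_j$. Then $\mathbb E[O_j(x)O_j(y)|\mathcal G]=\mathcal K_j(x,y)^2$. By (12), each Fourier coefficient obeys

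$$
\mathbb E\big|\overline{O_je^{-ik\cdot x}}\big|^2\le|\Lambda|^{-2}\,\mathbb E\operatorname{Tr}\mathcal K^2\le C\xi/|\Lambda| .
$$

The contributing part of $O_j$ thus has $L^2$ norm at most $C/\Gamma$. The product of the other factors is bounded in $L^2$ by (14). This proves (16).

Equations (14) and (16) show that $\|n-\tilde n\|_2$ and $\|\mathbb E[g^3|\mathcal G]\|_2$ are at most $CJ^{-1/2}+o(1)$. Here the diagonal terms contribute $\sum_j\|g_j^3\|_2\le CJ^{-1/2}$. Insert these bounds and (15) into

$$
\mathbb E[\psi^4|\mathcal G]=m^4+6m^2n+4m\,\mathbb E[g^3|\mathcal G]+\mathbb E[g^4|\mathcal G].
$$

Letting $J\to\infty$ gives (11). ∎

*Proof of Theorem 2.* Fix $R>1$, and let $v_x\in[1/R,R]$ be any $\mathcal G$-measurable field. A Gaussian maximizes entropy at given covariance, and $\ln\det B\le\operatorname{Tr}(B-1)$ for positive $B$. Together these give

$$
H(\nu(\cdot|\mathcal G)|\gamma)\ge\frac\beta2\langle m,(A+1)m\rangle+\frac\beta2\sum_x(1-v_x)n_x+\frac12\ln\frac{\det(A+v)}{\det(A+1)} .
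$$

Apply the Golden–Thompson inequality [15], $\operatorname{Tr}e^{-a(A+v)}\le\operatorname{Tr}e^{-aA}e^{-av}$, inside the formula $\ln B=\int_0^\infty(e^{-a}-e^{-aB})\,da/a$. The result is

$$
\ln\det(A+v)\ge\sum_x|\Lambda|^{-1}\sum_k\ln(A(k)+v_x).
$$

The sum over $k$ is evaluated by integrating (7) in $v$.

Now use $\mathbb E\,H(\nu(\cdot|\mathcal G)|\gamma)=H(\nu|\gamma)+I(\psi;\mathcal G)$ and (11), and optimize each $v_x$. We obtain

$$
F(\nu)\ge\mathbb E\,\overline{\tfrac12mAm+G^R_t(n,m)}-C\theta-o(1), \tag{17}
$$

where $G^R_t$ is $G_t$ with the supremum restricted to $v\in[1/R,R]$.

The functions $G^R_t$ are continuous and coercive, and they increase to $G_t$. Hence $\min G_t^R\to\min G_t$. Taking $\nu=\mu$ and using Lemma 2 proves the convergence. For $\lambda\ge\lambda_t$, uniqueness in Lemma 1 makes the limit differentiable, and concavity gives the statement about jumps. ∎

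From now on $\lambda<\lambda_t$, and $G_c=\min G_{t_c}$. Since $v_d,v_s>0$, the functions $G^R_{t_c}$ and $G_{t_c}$ agree near the minimizers when $R$ is large. By monotone convergence on the remaining compact set, we can fix $R$ so that they have the same minimum and the same minimizers.

To define contours, divide each row into segments of $\ell$ bonds and introduce the *row spins*

$$
a(j,x_2)=\frac{(-1)^{x_2}}{\ell}\sum_{x_1=j\ell}^{(j+1)\ell-1}\frac{\psi_{x_1,x_2}+\psi_{x_1+1,x_2}}2 .
$$

A row spin has *label* $b\in\{0,\pm m_s\}$ if $|a-b|\le m_s/4$. A *block* is a $2\ell\times1$ rectangle containing two adjacent segments in each of two adjacent rows. It is *bad* unless its four row spins share a label. According to the parity of $j$, the blocks form two families, each of which tiles the torus. Column spins and their blocks are defined by exchanging the axes.

Given $\alpha>0$, let $E(b_1,b_2)$ be the event that a fraction at least $1-\alpha$ of the column spins have label $b_1$, and a fraction at least $1-\alpha$ of the row spins have label $b_2$. If $b_1b_2=0$, let $X_b$ be the one of the five points whose last two coordinates are $(b_1,b_2)$.

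**Lemma 4.** *There is a constant $C_1$ such that, for each small $\alpha$ and all sufficiently small $\kappa>0$, the following holds. If $\xi$ and then $L$ are large and $|t-t_c|\le\kappa$, each of these events has probability less than $e^{-\kappa\beta|\Lambda|}$:*

*(i) all blocks of a given family are bad;*

*(ii) $E(b_1,b_2)$ occurs, for a given pair with $b_1b_2\ne0$;*

*(iii) $E(b_1,b_2)$ occurs, for a given pair with $b_1b_2=0$, and a given coordinate of $X-X_b$, taken with a given sign, exceeds $C_1\sqrt\alpha$.*

*Proof.* Suppose not, and condition on the event. By Lemma 2, the resulting state has $F\le G_c+C\kappa$, also when $F$ is evaluated at $t_c$. Apply Lemma 3 with $\theta=\kappa$.

On a unit plaquette $\square$, let $B_0,B_1,B_2,B_3$ be the averages over its corners of $m$, $(-1)^{x_1}m$, $(-1)^{x_2}m$ and $(-1)^{x_1+x_2}m$. By (2),

$$
\langle m,Am\rangle=\sum_\square\big[4\lambda B_0^2+(16\xi^2-4\lambda)B_3^2\big].
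$$

Define

$$
\Theta=\frac14\sum_{x\in\square}\big[G^R_{t_c}(n_x,m_x)-G_c\big]+\sum_{x,y\in\square}(n_x-n_y)^2+\lambda(B_0^2+B_3^2)\ge0 .
$$

From (17) and $\|\nabla n\|_2=o(1)$ we get

$$
\mathbb E\,\overline{\Theta+\lambda B_0^2+\xi^2B_3^2}\le C\kappa . \tag{18}
$$

If $\Theta=0$, all four corners are of the same type, disordered or striped, and $B_0=B_3=0$. This leaves exactly five patterns: $(n_d,0)$ and $(n_s,\pm m_s(-1)^{x_i})$ for $i=1,2$. They correspond to the five points.

Assign to each plaquette its nearest pattern, at distance $d_\square$. By compactness and the growth of $\Theta$, we have $d_\square^2\le\alpha/2+C_\alpha\Theta$. So $\mathbb E\,\overline{d_\square^2}\le\alpha$ when $\kappa$ is small.

A row spin of $m$ equals the average of $B_2\pm B_0$ over the $\ell$ plaquettes on one side of its segment. Also, for horizontally adjacent plaquettes,

$$
|B_2(\square')-B_2(\square)|\le|B_3(\square')|+|B_3(\square)| .
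$$

Hence, for any row spin and any plaquette in the same block, $|a(m)-B_2(\square)|^2$ is at most $C$ times the block average of $B_0^2+\xi^2B_3^2$. By Lemma 3, $a(\psi)-a(m)$ is $o(1)$ in mean square.

Together with (18), this shows that the row spins of $\psi$ differ from the pattern value of $B_2$, at the plaquettes of their blocks, by at most $C\alpha$ in mean square. The same holds for column spins and $B_1$.

In a bad block, some row spin differs from any given pattern value by more than $m_s/4$. This excludes (i).

On $E(b_1,b_2)$, all but an expected fraction $C\alpha$ of the plaquettes must have a pattern with $(B_1,B_2)=(b_1,b_2)$. This excludes (ii).

Finally, $\mathbb E\,M_i=\mathbb E\,\overline{B_i}+o(1)$, and $\mathbb E\,e=\mathbb E\,\overline{m^2+n}+o(1)$ by (9). Therefore $|\mathbb EX-X_b|\le C\sqrt\alpha$, which excludes (iii). ∎

*Proof of Theorem 1.* All interactions lie within plaquettes, so $\mu$ is reflection positive in lines through sites. The chessboard estimate [16,17] concerns a block event that is invariant under reflections of the block. It bounds the probability that the event occurs in $k$ specified blocks of a tiling by $\zeta^k$. Here $\zeta$ is the probability that it occurs in all blocks, raised to the power one over their number.

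Being bad is such an event, and each family has $|\Lambda|/(2\ell)$ blocks. Lemma 4(i) gives

$$
\zeta\le e^{-2\ell\kappa\beta}\le e^{-\kappa N}.
$$

Call a bond between neighbouring row spins bad if they do not share a label. If $k$ given bonds are bad, then at least $k/8$ specified blocks of one family are bad. This has probability at most $\zeta^{k/8}$.

If two row spins do not share a label, there is a dual circuit of bad bonds that surrounds one of them or winds around the torus. The probability of this is at most

$$
2\sum_{k\ge4}k\,3^k\zeta^{k/8}+C|\Lambda|\sum_{k\ge L/\ell}3^k\zeta^{k/8},
$$

which is below $\alpha^2$ for large $\xi$ and $L$.

Averaging over pairs of row spins and using Markov's inequality shows that, with probability at least $1-\alpha$, one label occupies a fraction at least $1-\alpha$ of them. The same holds for columns. So some $E(b_1,b_2)$ occurs with probability at least $1-2\alpha$. For $\alpha$ small in terms of $\eta$, parts (ii) and (iii) of Lemma 4 prove the first statement of (b), uniformly in $t$.

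By the exponential Chebyshev inequality, $e$ concentrates on the interval $[2f'(t+),2f'(t-)]$ as $L\to\infty$. At every point of differentiability in the window, $2f'(t)$ is therefore within $\eta$ of $\rho_d$ or of $\rho_s$.

Theorem 2 gives $f(t_c)=G_c+o(1)$. It also gives $f(t)\le G_c+\frac12(t-t_c)\rho+o(1)$ for both $\rho=\rho_d$ and $\rho=\rho_s$. By concavity, $2f'\ge\rho_s-o(1)$ for $t\le t_c-\kappa/2$, and $2f'\le\rho_d+o(1)$ for $t\ge t_c+\kappa/2$.

The monotone function $2f'$ thus passes from one neighbourhood to the other without taking any value between them. It must jump at a single point $t^*$. This proves (a), and the concentration of $e$ gives the rest of (b). Part (c) follows because finite-volume probabilities are continuous in $t$. ∎

In summary, the weak, fluctuation-induced first order melting of stripes proposed in Ref. [4] is a theorem for the models (1) and (3). It holds at fixed coupling and in the thermodynamic limit, with the latent heat (6). The Gaussian state that gives the leading free energy above the transition has a structure factor proportional to $1/(A+v_d)$, with the fourfold symmetry and the axial peaks of the tetragonal liquid. Unlike the isotropic Hartree calculation, which gives a first order transition at every coupling, the lattice problem has a threshold $\lambda_t$ beyond which the scaled latent heat vanishes.

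The result has three limitations. The contour estimate uses reflection positivity, which the full dipolar tail destroys. The number of layers must be large, so the monolayer simulated in Ref. [4] is not covered. Finally, we have not excluded residual order of amplitude $o(1)$ above $t^*$, or jumps of size $o(1)$ for $\lambda\ge\lambda_t$.

---

[1] Ar. Abanov, V. Kalatsky, V. L. Pokrovsky and W. M. Saslow, Phys. Rev. B **51**, 1023 (1995).

[2] I. Booth, A. B. MacIsaac, J. P. Whitehead and K. De'Bell, Phys. Rev. Lett. **75**, 950 (1995).

[3] A. Vaterlaus et al., Phys. Rev. Lett. **84**, 2247 (2000).

[4] S. A. Cannas, D. A. Stariolo and F. A. Tamarit, arXiv:cond-mat/0312531.

[5] S. A. Brazovskii, Sov. Phys. JETP **41**, 85 (1975); P. C. Hohenberg and J. B. Swift, Phys. Rev. E **52**, 1828 (1995).

[6] S. A. Cannas, M. F. Michelon, D. A. Stariolo and F. A. Tamarit, arXiv:cond-mat/0511058; S. A. Pighín and S. A. Cannas, arXiv:cond-mat/0611260.

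[7] J. S. M. Fonseca, L. G. Rizzi and N. A. Alves, arXiv:1206.4501; H. Komatsu, Y. Nonomura and M. Nishino, arXiv:1906.02954.

[8] A. Kalz, A. Honecker and M. Moliner, arXiv:1105.4836; S. Jin, A. Sen and A. W. Sandvik, arXiv:1110.5874; Y. Sun and Y. Fan, arXiv:2605.25946.

[9] H. Li and L.-P. Yang, arXiv:2103.09464; A. A. Gangat, arXiv:2306.12021; W. Zheng, T. Chen, Y. Deng and W. Zhang, arXiv:2610.25270.

[10] R. Kotecký and S. B. Shlosman, Commun. Math. Phys. **83**, 493 (1982); A. C. D. van Enter and S. B. Shlosman, arXiv:cond-mat/0205455; M. Biskup and R. Kotecký, arXiv:math-ph/0505011; M. Biskup, L. Chayes and N. Crawford, J. Stat. Phys. **122**, 1139 (2006).

[11] J. L. Lebowitz and E. Presutti, Commun. Math. Phys. **50**, 195 (1976).

[12] M. Talagrand, Geom. Funct. Anal. **6**, 587 (1996).

[13] B. Simon and R. B. Griffiths, Commun. Math. Phys. **33**, 145 (1973).

[14] R. Eldan, arXiv:1811.11530; A. El Alaoui and A. Montanari, arXiv:2109.00709.

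[15] S. Golden, Phys. Rev. **137**, B1127 (1965); C. J. Thompson, J. Math. Phys. **6**, 1812 (1965).

[16] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978); M. Biskup, arXiv:math-ph/0610025.

[17] M. Biskup, L. Chayes and S. A. Kivelson, arXiv:math-ph/0310001, where chessboard estimates are combined with fluctuation free energies in an $O(2)$ model with first and second neighbour couplings.
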